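\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}

\newcommand{\R}{\mathbf{R}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}
\title{Spectral gap for the interchange process\\ with time-dependent rates}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
Shuffle $n$ cards by any sequence of independent random swaps, each with its own pair of positions and its own probability. We show that for large $n$ the second singular value of this shuffle is exactly that of the motion of a single card, unless both are at most $\exp(-\frac1{25}\sqrt{\log n})$. Some such exception is necessary. This extends Aldous's spectral gap identity, for large $n$, to time-dependent rates, systematic scans, parallel updates and fixed sequences of block shuffles. For every $n$, the two gaps agree up to a universal constant. The proof does not use the octopus inequality.
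\end{abstract}

\section{Introduction}

\subsection{Aldous's identity and switching networks}
Place $n$ distinct cards on the set $V=\{1,\dots,n\}$, one at each position. In the interchange process, the cards at $x$ and $y$ are exchanged at a fixed rate $c_{xy}$. Aldous conjectured that its spectral gap equals that of the random walk performed by one card, and Caputo, Liggett and Richthammer \cite{clr} proved this. Cesi \cite{cesi}, Parzanchevski and Puder \cite{pp}, and Alon, Kozma and Puder \cite{akp} have asked which other shuffles have this property. We consider that question for shuffles whose moves follow a schedule.

A \emph{switch} exchanges the cards at two given positions with a given probability $q\in[0,1]$, and otherwise does nothing. A \emph{finite network} is a finite sequence of independent switches. A \emph{network} is any shuffle whose law is a limit of laws of finite networks. Examples are:
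\begin{itemize}
\item the interchange process with piecewise continuous rates $c_{xy}(t)$, run for a fixed time (by the Trotter product formula);
\item a systematic scan through the edges of a graph, or any fixed sequence of matchings whose edges are switched independently;
\item any fixed sequence of uniform shuffles of subsets of $V$, with arbitrary deterministic permutations in between. (The uniform shuffle of a set is the long-time limit of the interchange process on that set.)
\end{itemize}
For a network $T$, let $\sigma(T)$ be its second singular value. This is the worst-case factor by which $T$ contracts the $L^2$ distance to the uniform distribution on all $n!$ configurations. Thus $1-\sigma(T)^2$ is the spectral gap of the reversibilization $T^*T$ of Fill \cite{fill}. Let $\theta(T)$ be the same quantity for the position of one card. Then $\theta(T)\le\sigma(T)$.

\medskip
\noindent{\bf Problem.} When is $\sigma(T)=\theta(T)$?

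\medskip
\noindent{\bf Discussion.} For constant rates the two numbers are always equal, by \cite{clr}. That theorem gives nothing for a product of switches, because for $n\ge3$ each factor has $\sigma=\theta=1$. In fact equality can fail. Let $V=\{0,1\}^d$ with $d\ge2$, and for $i=1,\dots,d$ in turn put a switch with $q=\frac12$ on every edge of the cube in direction $i$. Each card ends at a uniform position, so $\theta=0$. But all probabilities are dyadic rationals and $1/n!$ is not, so $\sigma>0$.

\subsection{Results}
We show that in a large deck, equality can fail only when both numbers are close to zero. Theorem \ref{main} states that if $n$ exceeds an absolute constant, then every network on $n$ cards satisfies
\[
\theta(T)\ \le\ \sigma(T)\ \le\ \max\Bigl(\theta(T),\ e^{-\frac1{25}\sqrt{\log n}}\Bigr).
\]
In particular $\sigma(T)=\theta(T)$ whenever $\theta(T)\ge\frac12$ and $n$ is large. There is no assumption on the number, order or probabilities of the switches. For all $n$ we obtain $1-\sigma(T)\ge c\,(1-\theta(T))$ with a universal $c>0$ (Corollary \ref{alln}). As an example, we compute $\sigma$ exactly for the checkerboard scan of a large box (Corollary \ref{box}).

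\begin{remark}
We have not optimized the lower bound on $n$ or the size of the exceptional range. The theorem does not settle Caputo's conjecture on hypergraphs (see \cite{akp}). There the blocks are chosen at random times, which makes the switches dependent.
\end{remark}

\noindent{\bf Connection to earlier work.}
For constant rates, Aldous's conjecture was proved for complete graphs in \cite{ds}, for trees in \cite{hj}, and asymptotically for boxes in \cite{morris}. The general proof \cite{clr} rests on the octopus inequality, of which Zhu \cite{zhu} recently gave a new proof. The extensions in \cite{akp,pp} concern sums of moves. Scans and switching networks have been studied for their mixing times \cite{dr,czumaj} and as exact samplers \cite{ah}. We know of no earlier spectral comparison with one card that holds for all networks.

The closest work is that of Hermon, Kozma and Salez \cite{hks} and Alon \cite{alon}. In \cite{hks} the octopus inequality is used to compare a constant-rate interchange process with the one whose rates are its own one-card heat kernel. Alon uses this comparison to bound the spectrum on representations that involve many cards. Our Lemma \ref{smooth} is a substitute for the comparison that holds for every network, at the cost of a logarithm, and we use it in a similar way. It leaves eigenfunctions that depend on a polylogarithmic number of cards. For those, we show that very little mass can sit on configurations with two given positions occupied (Lemma \ref{pair}). This makes one card behave almost independently of the others (Lemma \ref{product}), which forces the eigenvalue $\rho$ to be at most about $\rho^2$.

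\section{Background}
Let $s_{xy}$ be the transposition of $x$ and $y$, with $s_{xx}$ the identity. It acts on $V^k$ coordinatewise, and hence on functions on $V^k$. Let $\F_k$ be the space of real functions on $V^k$ that vanish on tuples with a repeated entry, and put $\F_0=\R$. An element of $\F_k$ is a function of the positions of $k$ cards, and $\F_n$ is the regular representation of $S_n$. Inner products and norms without subscripts are those of $\ell^2$ with counting measure. We write $e_x$ for the indicator of $x$, and $\log$ is the natural logarithm.

A switch acts on each of these spaces as the self-adjoint operator
\[
\tau=(1-q)I+qs,\qquad s=s_{xy}.
\]
A finite network acts as $T=\tau_\ell\cdots\tau_1$. Its adjoint is the same network run backwards. Its action on $\F_1=\R^V$ is a doubly stochastic matrix, the \emph{one-card matrix}. The numbers $\theta(T)$ and $\sigma(T)$ are the norms of $T$ on the functions with sum zero in $\F_1$ and $\F_n$ respectively. Since $\F_k$ embeds in $\F_n$, we have $\|Tf\|\le\sigma(T)\|f\|$ for every $f\in\F_k$ with sum zero.

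We use two identities, both checked by expanding:
\begin{align}
\|f\|^2-\|\tau f\|^2&=q(1-q)\,\|f-sf\|^2,\label{loss}\\
\tau(u\otimes v)&=\tau u\otimes\tau v+q(1-q)\,(u-su)\otimes(v-sv).\label{leibniz}
\end{align}

We also use two standard facts about the irreducible representation $S^\mu$ of $S_n$ indexed by a partition $\mu$. First, by Young's rule, $S^\mu$ occurs in $\F_j$ if and only if $j\ge n-\mu_1$ (see \cite{sagan}). Second, $\sum_{x<y}s_{xy}$ acts on $S^\mu$ as the scalar $\sum_{(i,j)\in\mu}(j-i)$, the sum being over the boxes of $\mu$ \cite{ds}. This scalar is at most $\sum_i\binom{\mu_i}2\le n(\mu_1-1)/2$. Hence
\begin{equation}\label{content}
\sum_{x<y}\|f-s_{xy}f\|^2\ \ge\ n(n-\mu_1)\|f\|^2\qquad\text{for }f\in S^\mu.
\end{equation}

\section{Main result}
We begin with a general reduction. Summing an eigenfunction over the position of a card gives either an eigenfunction for fewer cards or zero. This is the dichotomy used in \cite{hj} and \cite[Proposition 1]{morris}, and we need it in the following form.

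\begin{proposition}\label{reduce}
Let $K$ be a self-adjoint finite network, and let $\rho$ be an eigenvalue of $K$ on the functions with sum zero in $\F_n$. Then there are $k\ge1$ and a nonzero $f\in\F_k$ such that $Kf=\rho f$, the sum of $f$ over any one coordinate is identically zero, and
\begin{equation}\label{depth}
\sum_{x<y}\|f-s_{xy}f\|^2\ge nk\|f\|^2 .
\end{equation}
\end{proposition}

\begin{proof}
The eigenvalue $\rho$ occurs on some nontrivial $S^\mu$. Let $k=n-\mu_1$, and choose the eigenvector $f$ in a copy of $S^\mu$ inside $\F_k$. Summation over one coordinate is a map $\F_k\to\F_{k-1}$ that commutes with $S_n$. It kills this copy, because $S^\mu$ does not occur in $\F_{k-1}$. Inequality \eqref{depth} is \eqref{content}.
\end{proof}

The next two lemmas will bound $k$. The first says that $Tf$ changes little under the exchange of two positions that the network is likely to reach from a common starting point.

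\begin{lemma}\label{smooth}
Let $T$ be a finite network with one-card matrix $M$, and let $R=MM^*$. For $0<\beta\le1$ and $f\in\F_k$,
\[
\sum_{x<z}R_{xz}^{1+\beta}\,\|Tf-s_{xz}Tf\|^2\ \le\ \frac{68}\beta\bigl(\|f\|^2-\|Tf\|^2\bigr).
\]
\end{lemma}

\begin{proof}
For a symmetric stochastic matrix $R$ and $h\in\F_k$, put
\[
B(R,h)=\sum_{x<z}R_{xz}^{1+\beta}\|h-s_{xz}h\|^2 .
\]
Then $B(I,f)=0$, and appending a switch $\tau$ to the network replaces $(R,h)$ by $(R',h')=(\tau R\tau,\tau h)$. Let $\tau=(1-q)I+qs$ with $s=s_{xy}$, and let $\Delta=\|h-sh\|^2$. By \eqref{loss} and telescoping, it suffices to show that
\begin{equation}\label{step}
B(R',h')-B(R,h)\le\frac{68}\beta\,q(1-q)\Delta .
\end{equation}

Consider first a pair disjoint from $\{x,y\}$. Its entry of $R$ is unchanged, and its transposition commutes with the contraction $\tau$. So its term does not increase.

For the pair $\{x,y\}$ itself, we have
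\[
R'_{xy}=R_{xy}+q(1-q)(R_{xx}+R_{yy}-2R_{xy})\le R_{xy}+2q(1-q)
\]
and $\|h'-sh'\|^2\le\Delta$. The function $t^{1+\beta}$ is increasing and $2$-Lipschitz on $[0,1]$, so this term increases by at most $4q(1-q)\Delta$.

Finally, fix $z\notin\{x,y\}$ and consider the pairs $\{x,z\}$ and $\{y,z\}$ together. Put $a=(I-s_{xz})h$ and $b=(I-s_{xz})sh$, so that $\|a-b\|^2\le4\Delta$. For $t\in[0,1]$ define
\[
r(t)=(1-t)R_{xz}+tR_{yz},\qquad w(t)=(1-t)a+tb,\qquad \varphi(t)=r(t)^{1+\beta}\|w(t)\|^2 .
\]
Since $s\,s_{xz}\,s=s_{yz}$, the two terms add up to $\varphi(0)+\varphi(1)$ before the switch, and to $\varphi(q)+\varphi(1-q)$ after it. We may assume that $r$ is not identically zero. On $(0,1)$,
\begin{align*}
\varphi''&=(1+\beta)\Bigl(\beta r^{\beta-1}\dot r^2\|w\|^2+4r^\beta\dot r\,\ip{w}{\dot w}\Bigr)+2r^{1+\beta}\|\dot w\|^2\\
&\ge-\frac{4(1+\beta)}\beta\,r^{1+\beta}\|\dot w\|^2\ \ge\ -\frac{32}\beta(R_{xz}+R_{yz})\Delta ,
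\end{align*}
where we used $\beta X^2-4XY\ge-4Y^2/\beta$. If $\varphi''\ge-\Lambda$, then $\varphi(t)\le(1-t)\varphi(0)+t\varphi(1)+\frac\Lambda2t(1-t)$. Therefore the two terms increase by at most $\frac{32}\beta(R_{xz}+R_{yz})q(1-q)\Delta$. Summing over $z$ gives at most $\frac{64}\beta q(1-q)\Delta$, and \eqref{step} follows.
\end{proof}

\begin{lemma}\label{complete}
There is an absolute constant $C_0$ with the following property. If $n\ge3$ and $T$ is a finite network with $\theta(T)\le\frac12$, then for all $f\in\F_k$,
\[
\sum_{x<z}\|Tf-s_{xz}Tf\|^2\le C_0\,n\log^3n\,\bigl(\|f\|^2-\|Tf\|^2\bigr).
\]
\end{lemma}

\begin{proof}
We use comparison along paths, as in \cite{dsc}. Put $d(x,z)=\|Tf-s_{xz}Tf\|$. For distinct $x,y,z$ we have $s_{xz}=s_{yz}s_{xy}s_{yz}$. So $d(x,z)\le d(x,y)+2d(y,z)$, and this is trivially true when two of the points coincide. Hence every sequence $x_0,\dots,x_m$ satisfies
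\begin{equation}\label{path}
d(x_0,x_m)^2\le4m\sum_{i=1}^md(x_{i-1},x_i)^2 .
\end{equation}
Let $R$ be as in Lemma \ref{smooth}. It has norm at most $\frac14$ on vectors with sum zero. Take $m=\lceil\log_4(2n)\rceil\le2\log n$. Then all entries of $R^m$ are at least $1/(2n)$.

Let $\tilde R$ be $R$ with all entries below $n^{-5}$ replaced by zero. One step of the chain $R$ uses a deleted entry with probability at most $n^{-4}$. So all entries of $\tilde R^m$ are at least $1/(2n)-mn^{-4}\ge1/(4n)$. Multiply \eqref{path} by $\prod_i\tilde R_{x_{i-1}x_i}$ and sum over all sequences. The row and column sums of $\tilde R$ are at most $1$, so
\[
\frac1{4n}\sum_{x,z}d(x,z)^2\le4m^2\sum_{x,z}\tilde R_{xz}\,d(x,z)^2 .
\]
With $\beta=1/\log n$ we have $\tilde R_{xz}\le e^5R_{xz}^{1+\beta}$. Now apply Lemma \ref{smooth}.
\end{proof}

We turn to eigenfunctions of few cards. We first need an estimate for one card. If a symmetric stochastic matrix has second singular value $\rho$, interpolation between $\ell^1$ and $\ell^2$ gives decay in $\ell^{4/3}$ at rate $\sqrt\rho$. That would just fail to be enough. Symmetry gives a strictly better rate, by an argument of Stroock--Varopoulos type. For related improvements of entropy bounds, see \cite{gmm}.

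\begin{lemma}\label{spread}
Let $S$ be a symmetric stochastic matrix on $V$ whose norm on vectors with sum zero is at most $\rho$, where $0<\rho\le\frac12$. Let $m\ge1$ and suppose that $n\ge\rho^{-4m-24}$. Then for every $x$,
\[
\|S^me_x\|_{4/3}\le19\,(0.95\sqrt\rho\,)^m .
\]
\end{lemma}

\begin{proof}
Put $z=0.95\sqrt\rho$, so that $\rho\le z\le\frac34$. Let
\[
w=\sum_{j=0}^mz^{-j}S^je_x,\qquad \chi=w^{2/3},\qquad \Omega=\|\chi\|^2=\|w\|_{4/3}^{4/3},
\]
with powers taken pointwise. Then $\Omega\ge1$ and $\|w\|_1\le4\rho^{-m}$. By H\"older's inequality and the hypothesis on $n$,
\[
\frac1n\|\chi\|_1^2\le n^{-1/3}\|w\|_1^{4/3}\le4^{4/3}\rho^8\le\frac\rho{20}.
\]
Hence $\ip\chi{S\chi}\le\rho\,\Omega+\frac1n\|\chi\|_1^2\le1.05\,\rho\,\Omega$. By the symmetry of $S$ and Cauchy--Schwarz,
\[
\ip{w^{1/3}}{Sw}=\sum_{a,b}S_{ab}\sqrt{\chi(a)\chi(b)}\;\frac{\chi(a)+\chi(b)}2
\le\Bigl(\ip\chi{S\chi}\cdot\frac{\Omega+\ip\chi{S\chi}}2\Bigr)^{1/2}\le0.9\sqrt\rho\;\Omega .
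\]
On the other hand, $Sw\ge z(w-e_x)$ pointwise. So
\[
\ip{w^{1/3}}{Sw}\ge z\bigl(\Omega-w(x)^{1/3}\bigr)\ge0.95\sqrt\rho\,(\Omega-\Omega^{1/4}).
\]
Comparing the two bounds gives $\|w\|_{4/3}=\Omega^{3/4}\le19$. Finally, $0\le S^me_x\le z^mw$.
\end{proof}

For $h\in\F_k$ with $k\ge2$, we introduce two quantities. For each $i$, regard $h$ as a matrix whose rows are indexed by the $i$th coordinate and whose columns are indexed by the other coordinates. Let $A(h)$ be the largest operator norm of these $k$ matrices. For $x\ne y$, let
\[
g_h(x,y)=\Bigl(\sum_{\mathbf x\,\ni\,x,y}h(\mathbf x)^2\Bigr)^{1/2},
\]
where the sum is over tuples containing both $x$ and $y$. Put $g_h(x,x)=0$, so that $g_h$ is a symmetric element of $\F_2$. Every row of each of the $k$ matrices has norm at most $A(h)$. Therefore
\begin{equation}\label{rows}
\sum_yg_h(x,y)^2=(k-1)\sum_{i=1}^k\ \sum_{\mathbf x:\,x_i=x}h(\mathbf x)^2\le k^2A(h)^2 .
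\end{equation}
Also $g_{sh}=sg_h$ for a transposition $s$, so the triangle inequality gives $g_{\tau h}\le\tau g_h$ for every switch. Thus, for every finite network $T$,
\begin{equation}\label{kato}
g_{Th}\le Tg_h\ \text{ pointwise},\qquad\text{and in particular}\qquad \max g_{Th}\le\max g_h .
\end{equation}

\begin{lemma}\label{pair}
Let $K$ be a self-adjoint finite network with $\theta(K)\le\rho$, where $0<\rho\le\frac12$. Let $f\in\F_k$, $k\ge2$, satisfy $Kf=\rho f$. If $m\ge1$ and $n\ge\rho^{-4m-24}$, then
\[
\max g_f\le1444\,k\,(0.91)^mA(f).
\]
\end{lemma}

\begin{proof}
Write $g=g_f$ and $A=A(f)$, and let $S$ be the one-card matrix of $K$. Fix $x\ne y$, and put
\[
\nu=e_x\otimes e_y+e_y\otimes e_x,\qquad p=S^m(e_x+e_y).
\]
For any vector $v$, the function $(v-sv)\otimes(v-sv)$ is nonpositive off the diagonal of $V^2$. So \eqref{leibniz} gives $\tau(v\otimes v)\le\tau v\otimes\tau v$ off the diagonal. Since $\nu\le(e_x+e_y)\otimes(e_x+e_y)$, induction on the switches shows that $K^m\nu\le p\otimes p$ off the diagonal. This is Liggett's correlation inequality \cite[Chapter VIII]{liggett}. Together with \eqref{kato} it yields
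\[
2\rho^mg(x,y)\le\ip{K^mg}\nu=\ip g{K^m\nu}\le\sum_{a,b}g(a,b)p(a)p(b).
\]
We bound the last sum in the manner of Littlewood's $4/3$ inequality. If $p(b)\le p(a)$, then $p(b)^2\le p(a)^{2/3}p(b)^{4/3}$. By the symmetry of $g$, Cauchy--Schwarz and \eqref{rows},
\begin{align*}
\sum_{a,b}g(a,b)p(a)p(b)&\le2\sum_ap(a)\sum_{b:\,p(b)\le p(a)}g(a,b)p(b)\\
&\le2kA\sum_ap(a)^{4/3}\,\|p\|_{4/3}^{2/3}\ =\ 2kA\,\|p\|_{4/3}^2 .
\end{align*}
By Lemma \ref{spread}, $\|p\|_{4/3}^2\le38^2(0.91\rho)^m$. Divide by $2\rho^m$.
\end{proof}

The last lemma gives a bound in the opposite direction.

\begin{lemma}\label{product}
Let $K$ be a self-adjoint finite network and let $\rho=\sigma(K)$. Let $f\in\F_k$, $k\ge2$, be nonzero and satisfy $Kf=\rho f$. Suppose that the sum of $f$ over any one coordinate is identically zero. Then
\[
\max g_f\ge(\rho-\rho^2)A(f).
\]
\end{lemma}

\begin{proof}
After permuting the coordinates, we may assume that $A=A(f)$ is attained at the first one. Let $u$ and $\Psi$ be corresponding unit singular vectors, so that $\ip f{u\otimes\Psi}=A$ and
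\[
A\,u(x)=\sum_{\mathbf y\in V^{k-1}}f(x,\mathbf y)\Psi(\mathbf y),\qquad A\,\Psi(\mathbf y)=\sum_xu(x)f(x,\mathbf y).
\]
The second formula shows that $\Psi\in\F_{k-1}$. The sums of $f$ over the first and over the second coordinate vanish, so both $u$ and $\Psi$ have sum zero. Hence $\|Ku\|\le\rho$ and $\|K\Psi\|\le\rho$.

Write $K=\tau_\ell\cdots\tau_1$, with $\tau_t=(1-q_t)I+q_ts_t$. Put
\[
u_t=\tau_t\cdots\tau_1u,\qquad \Psi_t=\tau_t\cdots\tau_1\Psi,\qquad f_t=\tau_{t+1}\cdots\tau_\ell f,
\]
and let $a_t=(I-s_t)u_{t-1}$ and $b_t=(I-s_t)\Psi_{t-1}$. Applying \eqref{leibniz} at each switch gives
\begin{equation}\label{duhamel}
\rho A=\ip f{K(u\otimes\Psi)}=\ip f{Ku\otimes K\Psi}+\sum_{t=1}^\ell q_t(1-q_t)\ip{f_t}{a_t\otimes b_t}.
\end{equation}
The first term on the right is at most $\rho^2A$.

For the other terms, suppose that $s_t=s_{xy}$. Then $a_t$ vanishes outside $\{x,y\}$, and $b_t$ vanishes on tuples that avoid $\{x,y\}$. So a tuple with distinct entries in the support of $a_t\otimes b_t$ contains both $x$ and $y$. Since $f_t\in\F_k$, Cauchy--Schwarz and \eqref{kato} give
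\[
\ip{f_t}{a_t\otimes b_t}\le g_{f_t}(x,y)\,\|a_t\|\,\|b_t\|\le(\max g_f)\,\|a_t\|\,\|b_t\| .
\]
By \eqref{loss}, the sums $\sum_tq_t(1-q_t)\|a_t\|^2$ and $\sum_tq_t(1-q_t)\|b_t\|^2$ telescope, and each is at most $1$. So the sum in \eqref{duhamel} is at most $\max g_f$.
\end{proof}

\begin{theorem}\label{main}
There is an absolute constant $n_0$ such that for $n\ge n_0$, every network $T$ on $n$ cards satisfies
\[
\sigma(T)\le\max\bigl(\theta(T),\epsilon_n\bigr),\qquad\text{where }\epsilon_n=e^{-\frac1{25}\sqrt{\log n}}.
\]
In particular, $\sigma(T)=\theta(T)$ whenever $\sigma(T)>\epsilon_n$.
\end{theorem}

\begin{proof}
Both $\sigma$ and $\theta$ are continuous in the law of the shuffle, so we may assume that $T$ is finite. Write $\sigma=\sigma(T)$ and $\theta=\theta(T)$, and suppose that $\sigma>\max(\theta,\epsilon_n)$. For each $r\ge1$, the finite network $K=(T^*T)^r$ is self-adjoint and positive semidefinite, with $\sigma(K)=\sigma^{2r}$ and $\theta(K)=\theta^{2r}$.

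We first note that $\sigma<1$. Indeed, since $\theta<1$, we can choose $r$ with $\theta^{2r}\le\frac12$. If $\sigma=1$, then $K$ fixes a nonzero function with sum zero in $\F_n$. By Lemma \ref{complete} this function is invariant under every transposition, which is impossible.

Now let $r$ be the least positive integer with $\rho:=\sigma^{2r}\le\frac12$. If $r=1$, then $\rho>\epsilon_n^2$. If $r>1$, then $\sigma^2$ and $\sigma^{2(r-1)}$ both exceed $\frac12$, so $\rho>\frac14$. For large $n$ we have in either case
\begin{equation}\label{range}
\log(1/\rho)\le\tfrac2{25}\sqrt{\log n}.
\end{equation}
The number $\rho=\sigma(K)$ is an eigenvalue of $K$ on the functions with sum zero, and $\theta(K)<\rho$. Take $k$ and $f$ from Proposition \ref{reduce}. There are two cases.

\medskip
\noindent{\bf Case 1:} $k=1$. Then $f$ is an eigenvector of the one-card matrix of $K$, with sum zero and eigenvalue $\rho$. This contradicts $\theta(K)<\rho$.

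\medskip
\noindent{\bf Case 2:} $k\ge2$. Apply Lemma \ref{complete} to $K$ and $f$, and use \eqref{depth}. This gives $\rho^2nk\le C_0\,n\log^3n$, that is,
\[
k\le C_0\,\rho^{-2}\log^3n .
\]
Put $m=\lceil11\log(3000k/\rho)\rceil$. By the bound on $k$ and \eqref{range},
\[
m\le33\log(1/\rho)+33\log\log n+O(1)\le\tfrac{66}{25}\sqrt{\log n}+O(\log\log n).
\]
Hence
\[
(4m+24)\log(1/\rho)\le\bigl(\tfrac{528}{625}+o(1)\bigr)\log n,
\]
where the $o(1)$ depends only on $n$. For large $n$ we therefore have $n\ge\rho^{-4m-24}$, and Lemma \ref{pair} applies. Since $(0.91)^{11}<e^{-1}$, it gives
\[
\max g_f\le\frac{1444}{3000}\,\rho\,A(f)<\frac\rho2\,A(f).
\]
But Lemma \ref{product} gives $\max g_f\ge(\rho-\rho^2)A(f)\ge\frac\rho2A(f)$, a contradiction.
\end{proof}

\begin{remark}
The example on the cube in the introduction shows that, for infinitely many $n$, the number $\epsilon_n$ cannot be replaced by $0$. For constant rates run for a short time, $\theta$ is close to $1$, and Theorem \ref{main} reduces to the theorem of \cite{clr} on graphs with at least $n_0$ vertices. That theorem was not used in the proof.
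\end{remark}

Small decks can be included at the cost of a constant.

\begin{corollary}\label{alln}
There is an absolute constant $c>0$ such that for every $n\ge2$ and every network $T$,
\[
c\,(1-\theta(T))\le1-\sigma(T)\le1-\theta(T).
\]
\end{corollary}

\begin{proof}
Only the first inequality needs proof. Enlarge $n_0$ so that $\epsilon_{n_0}\le\frac12$. For $n\ge n_0$, Theorem \ref{main} gives the claim with $c=\frac12$. For $n=2$ we have $\sigma=\theta$.

Let $3\le n<n_0$. We may assume that $T$ is finite and $\theta<1$. Put $r=\lceil1/(1-\theta)\rceil\le2/(1-\theta)$, $K=(T^*T)^r$ and $\rho=\sigma^{2r}$. Then $\theta(K)\le\frac12$. Proposition \ref{reduce} and Lemma \ref{complete} give $\rho^2\le C_0\log^3n_0\,(1-\rho^2)$. Therefore
\[
\frac1{1+C_0\log^3n_0}\le1-\sigma^{4r}\le4r(1-\sigma)\le\frac{8(1-\sigma)}{1-\theta}. \qedhere
\]
\end{proof}

We finish with an example in which the theorem gives an explicit answer. Let $V=\{1,\dots,L\}^d$ with $L\ge3$. The \emph{checkerboard scan} treats the directions $i=1,\dots,d$ in turn. In direction $i$, it first applies switches with $q=\frac12$ to all edges whose lower endpoint has odd $i$th coordinate. It then does the same for the remaining edges in that direction.

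\begin{corollary}\label{box}
If $L^d$ exceeds an absolute constant, then the checkerboard scan has second singular value exactly $\cos(\pi/L)$.
\end{corollary}

\begin{proof}
The one-card matrix is $(E_2E_1)^{\otimes d}$. Here $E_1$ and $E_2$ are the orthogonal projections of $\R^L$ that average over the odd and over the even edges of the path. If $\Delta$ is the Laplacian of the path, then $E_1+E_2=2I-\frac12\Delta$. So on vectors with sum zero, $E_1+E_2$ has norm $1+\cos(\pi/L)$. Both projections are nonzero on this subspace, and any two nonzero orthogonal projections satisfy $\|E_1+E_2\|=1+\|E_2E_1\|$. Thus the second singular value of $E_2E_1$ is $\cos(\pi/L)$, and the same holds for its $d$th tensor power. Since $\cos(\pi/L)\ge\frac12\ge\epsilon_n$ for large $n=L^d$, Theorem \ref{main} applies.
\end{proof}

\end{document}
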